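\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\vspan}{\mathrm{Span}}

\title{On the shellability of complete fans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $d\ge 4$ there is a smooth complete fan in $\R^d$ that is not shellable, and not even constructible. The obstruction is the rank of a matrix of linking numbers. We turn the example into a connector of bounded size that can be inserted into any complete simplicial fan, and obtain smooth complete toric varieties with no invariant affine paving. Linking numbers also yield constructible spheres that are not shellable, in every dimension at least $3$.
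\end{abstract}

\maketitle

\section{Introduction}

A convex polytope with the origin in its interior determines a complete fan, by coning over its faces. Not every complete fan arises in this way, but much of the combinatorics of polytopes carries over to all of them. Since the boundary of a polytope is shellable~\cite{BM}, one is led to an old question: \emph{is every complete simplicial fan shellable?} Equivalently, is every star-shaped simplicial sphere shellable? For fans in $\R^d$ with $d\le3$ the answer is yes, because all triangulated $2$-spheres are shellable~\cite{DK}.

Kleinschmidt and Onn~\cite{KO} showed that complete simplicial fans have the weaker property of being partitionable, and left shellability open. Rudin~\cite{Ru} found an unshellable linear triangulation of the tetrahedron, but her argument depends on the boundary, and her ball is constructible (see~\cite{HZ}). Two barycentric subdivisions make any linear triangulation of a polytope shellable~\cite{AB}. Sweeping a fan in a fixed direction can fail already in $\R^3$~\cite{Ju,EH}, although other shellings exist there.

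Unshellable $3$-spheres do exist. The standard examples contain a complicated knot with very few edges~\cite{Li,HZ,EhH}, and Armentrout~\cite{Ar} used links to treat cell partitions. However, these examples need curved edges: three geodesic edges, for instance, lie on a great $2$-sphere and cannot form a knot.

We use instead a graph with many more edges than vertices, and consider the linking numbers of all its cycles at once. This answers the question in every dimension.

\begin{theorem}[Fans need not be shellable]\label{thm:fans}
Let $d\ge4$.
\begin{enumerate}[(a)]
\item There is a smooth complete fan in $\R^d$ that is not constructible. In particular, it is not shellable.
\item The $(d-1)$-simplex has a linear triangulation, with no new vertices on the boundary, that is not constructible.
\end{enumerate}
\end{theorem}

The construction loosely resembles that of Adiprasito, Kalmanovich and Nevo~\cite{AKN}. They supplement projective transformations of a cube with normal transformations, realize each normal transformation as one floor of a tower, and use towers of bounded size as connectors. We take a single floor, with a square grid at the bottom and at the top, and join the two grids by all possible segments. These segments are indexed by a discrete $4$-cube. Moving up the floor rescales the two Minkowski summands of the cross-section, which resembles a normal transformation. Combined with a reflection, it lets us read the segments in four lexicographic orders, one for each axis of the cube, and no ball can bisect the segments while respecting all four.

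As in~\cite{AKN}, the outcome is a connector whose size depends only on the dimension. An \emph{invariant affine paving} of a complex toric variety $V$ is a chain $\emptyset=Z_0\subset Z_1\subset\dots\subset Z_N=V$ of closed torus-invariant subsets with every $Z_i\setminus Z_{i-1}$ isomorphic to an affine space. Smooth projective toric varieties have one, and this is the usual route to their homology~\cite[Section 5.2]{Fu}.

\begin{theorem}\label{thm:connector}
Let $d\ge4$.
\begin{enumerate}[(a)]
\item (Bounded connector) There is a constant $c_d$ such that any complete simplicial fan in $\R^d$ can be made non-constructible by subdividing any one maximal cone simplicially, with $c_d$ new rays, all in the interior of that cone. Smooth fans remain smooth.
\item (No invariant paving) For every smooth complete toric variety $V$ of dimension $d$ there is a toric morphism $V'\to V$, which is an isomorphism outside one fixed point of $V$, such that $V'$ is smooth and complete and has no invariant affine paving.
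\end{enumerate}
\end{theorem}

Finally, we turn to a second question: \emph{is every constructible sphere shellable?} For balls the two notions differ, by Rudin's example. For spheres the question is left undecided in~\cite{HZ,BZ}, and we know of no earlier answer. Twisting one floor and stacking copies of it gives the following.

\begin{theorem}[Constructible spheres need not be shellable]\label{thm:spheres}
For every $k\ge3$ there is a constructible simplicial $k$-sphere that is not shellable.
\end{theorem}

\paragraph{Outline} Section~\ref{sec:prelim} collects definitions and the facts we quote. Section~\ref{sec:graph} builds the graph, and Section~\ref{sec:connector} derives Theorems~\ref{thm:fans} and~\ref{thm:connector} from it. Theorem~\ref{thm:spheres} is proved in Section~\ref{sec:spheres}. Section~\ref{sec:concluding} contains an extension and some problems.

\section{Preliminaries}\label{sec:prelim}

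General references are~\cite{Bj} for simplicial complexes and~\cite{CLS} for fans and toric varieties.

\subsection{Two notions of decomposability}

Let $K$ be a finite pure simplicial complex of dimension $k$.

\begin{definition}
$K$ is {\bf shellable} if its facets have an ordering $F_1,F_2,\dots$ such that, for every $i$, the faces of $F_i$ lying in no earlier facet have a unique minimal element. It is {\bf constructible} if it is a simplex, or the union of two constructible $k$-complexes whose intersection is a constructible $(k-1)$-complex.
\end{definition}

The following facts are classical; see~\cite[Section 11]{Bj} and~\cite{DK,HZ}.

\begin{lemma}\label{lem:facts}
\begin{enumerate}[(a)]
\item Shellable complexes are constructible. Triangulated $2$-discs and $2$-spheres are shellable.
\item Both properties pass to links of faces and to cones.
\item A constructible $k$-complex in which every $(k-1)$-face lies in at most two facets is a PL ball or a PL sphere.
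\end{enumerate}
\end{lemma}

\subsection{Fans}

A fan in $\R^d$ is {\bf complete} if its cones cover $\R^d$. It is {\bf simplicial} if each cone is generated by linearly independent vectors, and {\bf smooth} if each cone is generated by part of a basis of $\Z^d$. We call a simplicial fan shellable or constructible if the simplicial complex it cuts out on the unit sphere is. In a complete simplicial fan, the link of a cone $\tau$ is the complex of a complete simplicial fan in $\R^d/\vspan(\tau)$.

\begin{lemma}\label{lem:completion}
Every smooth fan is a subfan of a smooth complete fan.
\end{lemma}
\begin{proof}
Every rational fan is a subfan of a complete rational fan~\cite{Su,EI}. Every rational fan has a smooth refinement that contains all its smooth cones~\cite[Theorem 11.1.9]{CLS}.
\end{proof}

\subsection{Linking numbers}

All chains have coefficients in $\F_2$, so a {\bf cycle} of a graph is a set of edges in which every vertex has even degree. For $1$-cycles $C,D$ with disjoint supports in $\R^3$ or $S^3$, the {\bf linking number} $\lk(C,D)\in\F_2$ is the intersection number of $C$ with any $2$-chain bounded by $D$. It is symmetric and bilinear. It is invariant under homotopies that keep $C$ away from $D$; each cycle may cross itself.

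\begin{lemma}\label{lem:ball}
Let $K$ be a triangulated $3$-sphere and $L\ne K$ a constructible $3$-dimensional subcomplex. Let $L'$ be generated by the facets outside $L$. If $C$ and $D$ are disjoint $1$-cycles in $L$ and $L'$ respectively, then $\lk(C,D)=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:facts}$(c)$, $L$ is a ball, since $S^3$ does not properly contain a $3$-sphere. Its interior is open in $K$ by invariance of domain, so it misses $L'$. Thus $L\setminus D$ is a ball with part of its boundary removed. This space is contractible, so $C$ bounds a $2$-chain disjoint from $D$.
\end{proof}

\section{No constructible fan contains a certain straight-line graph}\label{sec:graph}

Put $s=72$, $m=s^4$ and $I=\{0,\dots,s-1\}$, and write $(\xi,\eta,\zeta)$ for the coordinates of $\R^3$. Our graph $G$ is the disjoint union of five copies $X,Y_1,\dots,Y_4$ of the complete bipartite graph $K_{s^2,s^2}$. We first draw it with crossings, and remove them afterwards.

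The vertices of $X$ are the points of $I^2\times\{0,1\}$. For each $u\in I^4$ it has an edge from $(u_1,u_2,0)$ to $(u_3,u_4,1)$. Let $\lambda=1+s^2$. For $r=1,\dots,4$, the table defines a horizontal plane $\Pi_r$ and an affine function $h$ on it. The last column is the value $h_r(u)$ of $h$ at the point where the edge $u$ crosses $\Pi_r$.
$$
\begin{array}{c|c|c|c}
r&\Pi_r&h&h_r(u)\\ \hline
1&\zeta=s^2/\lambda&\lambda(\xi+s\eta)&s^3u_4+s^2u_3+su_2+u_1\\
2&\zeta=s^2/\lambda&\lambda(s\xi+\eta)&s^3u_3+s^2u_4+su_1+u_2\\
3&\zeta=1/\lambda&\lambda(\xi+s\eta)&s^3u_2+s^2u_1+su_4+u_3\\
4&\zeta=1/\lambda&\lambda(s\xi+\eta)&s^3u_1+s^2u_2+su_3+u_4
\end{array}
$$
Each $h_r$ is a bijection from $I^4$ to $\{0,\dots,m-1\}$, and
\begin{equation}\label{eq:consecutive}
h_r(u+e_r)=h_r(u)+1\qquad\text{whenever } u,\,u+e_r\in I^4.
\end{equation}
When $r$ is fixed, we write $x_j$ for the edge $u$ with $h_r(u)=j$.

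On $\Pi_r$ use the affine coordinates $(g,h)$, where $g=\xi/s$. The edges of $X$ cross $\Pi_r$ at points with $0\le g\le1$. Draw $Y_r$ inside $\Pi_r$, with vertices
$$
\left(-4m,\ 2s^2p+\tfrac12\right)\quad\text{and}\quad\left(4m,\ 2q+\tfrac12\right),\qquad 0\le p,q<s^2.
$$
Let $y_k$, for $k=s^2p+q$, be the edge joining the two displayed points. It passes through $(0,k+\frac12)$ with slope less than $\frac14$ in absolute value. Hence $k<h<k+1$ on the part of $y_k$ where $0\le g\le1$. In particular, $Y_r$ is disjoint from $X$.

Choose a tetrahedron $\Delta$ containing the drawing in its interior. Choose $\epsilon>0$ so small that, when the vertices move by less than $\epsilon$, the drawing stays in the interior of $\Delta$ and $X$ stays disjoint from every $Y_r$. A straight-line drawing obtained by such a move is {\bf admissible} if any four vertices are affinely independent. Admissible drawings are embeddings of $G$.

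\begin{lemma}\label{lem:matrix}
In an admissible drawing, for all cycles $C$ of $X$ and $D$ of $Y_r$,
$$
\lk(C,D)=\#\{(j,k)\mid x_j\in C,\ y_k\in D,\ j\le k\}\pmod 2.
$$
\end{lemma}
\begin{proof}
By homotopy invariance we may compute in the unperturbed drawing. Let $Q_k\subset\Pi_r$ be the trapezoid between $y_k$ and the line $h=-1$, over $|g|\le4m$. Then $\sum_{y_k\in D}Q_k$ has boundary $D$. Indeed, the lateral sides cancel because all degrees in $D$ are even, and the bases cancel because a cycle of a bipartite graph has an even number of edges. The edge $x_j$ crosses the interior of $Q_k$ once, transversally, if $j\le k$, and misses $Q_k$ otherwise.
\end{proof}

The next lemma uses that $G$ has few vertices.

\begin{lemma}\label{lem:rank}
Fix $r$. Color the edges of $X$ and $Y_r$ red and blue, and suppose that $\lk(C,D)=0$ whenever $C\subseteq X$ and $D\subseteq Y_r$ are monochromatic cycles of different colors. Then $x_k$ and $x_{k+1}$ have different colors for fewer than $16s^2$ indices $k$.
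\end{lemma}
\begin{proof}
Choose a color. Let $R$ be the set of $j$ such that $x_j$ has this color, and $S$ the set of $k$ such that $y_k$ has the other one. Let $M$ be the $R\times S$ matrix over $\F_2$ with $M_{jk}=1$ exactly when $j\le k$.

The cycles supported on $R$ form a subspace of $\F_2^R$ of codimension at most $2s^2-1$: there is one parity condition for each vertex of $X$, and these conditions sum to zero. The same holds for $S$. By Lemma~\ref{lem:matrix}, the bilinear form $M$ vanishes on the product of these two subspaces. Restricting one argument of a bilinear form to a hyperplane lowers the rank by at most one, so
$$
\mathrm{rank}\,M\le 4s^2-2.
$$

Put $J_0=S\cap R$ and $J_1=\{k\in S\mid k+1\in R\}$. The submatrix with rows $J_0$ and columns $J_0$ is triangular with unit diagonal, so it has rank $|J_0|$. The submatrix with rows $J_1+1$ and columns $J_1$ has ones exactly above the diagonal, so it has rank at least $|J_1|-1$. Therefore $|J_0|+|J_1|<8s^2$.

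If $x_k$ and $x_{k+1}$ differ in color, then one of them differs from $y_k$. So $k\in J_0\cup J_1$ for one of the two choices of color.
\end{proof}

Identify $\Delta$ affinely with $\conv(e_1,\dots,e_4)\subset\R^4$. The cones over the vertices and edges of an admissible drawing then form, with the origin, a $2$-dimensional fan in $\R^4$. We call it an {\bf admissible fan}.

\begin{proposition}\label{prop:main}
A complete simplicial fan in $\R^4$ that has an admissible subfan is not constructible.
\end{proposition}
\begin{proof}
Let $K$ be the corresponding triangulation of $S^3$. Radial projection embeds $G$ as a subcomplex of $K$ and preserves linking numbers. Suppose that $K$ is constructible.

\begin{enumerate}
\item Assign every edge of $G$ to one facet containing it. The \emph{weight} of a subcomplex is the number of edges of $X$ assigned to its facets. Thus $K$ has weight $m$, and a single facet has weight at most $6$. Split $K$ as in the definition of constructibility, keep a part of at least half the weight, and repeat until the weight is at most $2m/3$. We arrive at a constructible $3$-dimensional subcomplex $L$ of weight between $m/3$ and $2m/3$.

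\item Color an edge of $G$ red if it is assigned to a facet of $L$, and blue otherwise. By Lemma~\ref{lem:ball}, the hypothesis of Lemma~\ref{lem:rank} holds for every $r$. Regard the coloring of $X$ as a coloring of the points of $I^4$, and call a pair $\{u,u+e_r\}\subset I^4$ a \emph{step}. By~\eqref{eq:consecutive} and Lemma~\ref{lem:rank}, fewer than $64s^2$ steps are bichromatic.

\item We bound the same number from below by the usual canonical path argument. At least $\frac49s^8$ ordered pairs $(u,v)$ of points of $I^4$ have different colors. Walk from $u$ to $v$ by changing the first coordinate monotonically, then the second, and so on. Each of these walks uses a bichromatic step. A given step in direction $r$ is used by at most $s^5/2$ walks: it determines $v_i$ for $i<r$ and $u_i$ for $i>r$, which leaves at most $s^2/2$ choices for $(u_r,v_r)$ and $s^3$ choices for the remaining coordinates. Hence at least $\frac89s^3$ steps are bichromatic.
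\end{enumerate}

Since $s=72$, we have $\frac89s^3=64s^2$, a contradiction.
\end{proof}

\section{A smooth connector and connected sums of fans}\label{sec:connector}

We first make the admissible fan smooth. Call a pair of lattice vectors {\bf unimodular} if it is part of a lattice basis.

\begin{lemma}\label{lem:lattice}
Let $W\subset\Z^4$ be finite, and let $e\in\Z^4$ form a unimodular pair with every $w\in W$. Let $U\subseteq\R^4$ be nonempty, open and invariant under positive scaling. Then some $v\in U\cap\Z^4$ forms a unimodular pair with every $w\in W$.
\end{lemma}
\begin{proof}
Pick $z\in U\cap\Z^4$ outside all the planes $\vspan(e,w)$. For $w\in W$, denote images in $\Z^4/\Z w\cong\Z^3$ by bars. Then $\bar e$ is primitive, and the matrix $(\bar e,\bar z)$ has a nonzero $2\times2$ minor $\delta_w$. Put $v=e+nz$, where $n$ is a positive multiple of all the $\delta_w$, large enough that $v\in U$.

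A prime dividing $\bar v$ divides all $2\times2$ minors of $(\bar v,\bar z)$, which equal those of $(\bar e,\bar z)$. It therefore divides $\delta_w$, hence $n$, hence $\bar e$. This is impossible, so $\bar v$ is primitive, as required.
\end{proof}

\begin{corollary}\label{cor:smooth}
There is a smooth admissible fan $\Gamma$.
\end{corollary}
\begin{proof}
The graph $G$ is bipartite. Choose lattice vectors for its vertices one at a time by Lemma~\ref{lem:lattice}. For the first vertex class take $W=\{e_1\}$ and $e=e_2$. For the second, let $W$ consist of the vectors of the first class, and take $e=e_1$. Each time, let $U$ be the open cone over the $\epsilon$-neighborhood of the vertex, minus all subspaces spanned by at most three earlier vectors.
\end{proof}

Now let $d\ge4$, and let $O$ be the nonnegative orthant of $\R^d$. The columns $f_1,\dots,f_d$ of the matrix $(\min(i,j))_{i,j}$ form a lattice basis and lie in the interior of $O$. Place $\Gamma$ in $\vspan(f_1,\dots,f_4)$ by sending $e_i$ to $f_i$. Let $\tau$ be the cone generated by $f_5,\dots,f_d$, so $\tau=\{0\}$ if $d=4$. The cones $\gamma+\tau$ with $\gamma\in\Gamma$, together with their faces, form a smooth fan $\Gamma_d$.

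Let $\Sigma_0$ be the standard fan of $\mathbb{P}^d$ with the maximal cone $O$ removed. Its support is the complement of the interior of $O$, so it meets the support of $\Gamma_d$ only at the origin. Thus $\Sigma_0\cup\Gamma_d$ is a smooth fan. Extend it to a smooth complete fan $\Sigma_1$ by Lemma~\ref{lem:completion}. The cones of $\Sigma_1$ contained in $O$ form a smooth subdivision $\Omega_d$ of $O$, which contains $\Gamma_d$ and every proper face of $O$.

\begin{definition}
We call $\Omega_d$ the {\bf connector}. Let $\sigma$ be a maximal cone of a complete simplicial fan $\Sigma$ in $\R^d$. Choose a linear isomorphism taking $O$ to $\sigma$, lattice preserving if $\sigma$ is smooth. The {\bf connected sum} $\Sigma\#_\sigma\Omega_d$ is the fan obtained by replacing $\sigma$ with the image of $\Omega_d$.
\end{definition}

\begin{proof}[Proof of Theorems~\ref{thm:fans} and~\ref{thm:connector}$(a)$]
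The fan $\Sigma\#_\sigma\Omega_d$ is complete and simplicial, and it is smooth if $\Sigma$ is. Its new rays are the images of the interior rays of $\Omega_d$; let $c_d$ be their number. The link of the image of $\tau$ comes from a complete simplicial fan in a $4$-dimensional space, which contains a linearly isomorphic copy of $\Gamma$. This link is not constructible, by Proposition~\ref{prop:main}. By Lemma~\ref{lem:facts}$(b)$, neither is $\Sigma\#_\sigma\Omega_d$. This proves Theorem~\ref{thm:connector}$(a)$, and the special case $\Sigma_1$ proves Theorem~\ref{thm:fans}$(a)$.

Intersecting $\Omega_d$ with $\conv(e_1,\dots,e_d)$ gives a linear triangulation of the $(d-1)$-simplex whose boundary is not subdivided. The complex of $\Sigma_1$ is the union of this triangulation and a cone over its boundary. That boundary and that cone are constructible, while $\Sigma_1$ is not. Theorem~\ref{thm:fans}$(b)$ follows.
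\end{proof}

Subdividing only the cone $\sigma$ gives a toric morphism that is an isomorphism outside the fixed point of $\sigma$. So Theorem~\ref{thm:connector}$(b)$ follows from the next lemma, which is the converse of the construction in~\cite[Section 5.2]{Fu}.

\begin{lemma}
If a smooth complete toric variety $V$ has an invariant affine paving, then its fan is shellable.
\end{lemma}
\begin{proof}
The cell $Z_i\setminus Z_{i-1}$ is irreducible, invariant and locally closed. It is therefore an invariant open subset of the orbit closure of some cone $\tau_i$. Being affine, it is the chart of a single cone of that toric variety. So it consists of the orbits of the cones in an interval $[\tau_i,\sigma_i]$ of the face poset. As affine space has no nonconstant units, $\sigma_i$ is maximal.

The invariant open set $V\setminus Z_{i-1}$ corresponds to a subfan. This subfan is the disjoint union of the intervals $[\tau_j,\sigma_j]$ with $j\ge i$, so it is generated by $\sigma_i,\dots,\sigma_N$. Hence $\tau_i$ is the unique minimal face of $\sigma_i$ lying in none of $\sigma_{i+1},\dots,\sigma_N$, and $\sigma_N,\dots,\sigma_1$ is a shelling.
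\end{proof}

\section{Separating constructible from shellable spheres}\label{sec:spheres}

We now stack many copies of a twisted floor. Constructibility lets us remove a whole floor and split it afterwards. A shelling has to pass through each floor in place, and the twist will prevent this.

Let $P=[-5,5]\times[-2,2]\times[-1,1]$, with halves $A=P\cap\{\eta\le0\}$ and $B=P\cap\{\eta\ge0\}$. Mark the points
$$
a=(0,-1,0),\quad b=(0,1,0),\quad v_i=(i,-1,1),\quad w_i=(i,1,1)\qquad(1\le i\le4).
$$
Let $\beta$ be the boundary of the rectangle $[1,4]\times[-1,1]\times\{1\}$. It passes through all $v_i$ and $w_i$, and divides $\partial P$ into two discs $S^+$ and $S^-$. The four sheared boxes
$$
W_i=\left\{|\xi-i\zeta|\le\tfrac15,\ \ |\eta|\le\tfrac32,\ \ \tfrac12\le\zeta\le1\right\}
$$
are disjoint. Of the eight segments $av_j$ and $bw_j$, only $av_i$ and $bw_i$ meet $W_i$, and they cross it from bottom to top as two parallel strands.

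By isotopy extension, there is a PL homeomorphism $\theta$ of $P$ that preserves $\zeta$, is the identity outside the boxes, and gives the two strands in each box one full twist. It fixes all the marked points.

Triangulate $\partial A\cup\partial B$ so that $\theta^{-1}(\beta)$, $A\cap B$ and the points $v_i,w_i$ are subcomplexes, and subdivide barycentrically once. Cone $\partial A$ from $a$ and $\partial B$ from $b$, and apply $\theta$. We obtain a triangulation $T$ of $P$ in which $\beta$, $S^+$ and $S^-$ are induced subcomplexes. Its edges $av_i$ and $bw_i$ are the images under $\theta$ of the straight segments.

Take copies $T_1,\dots,T_{98}$ of $T$, the {\bf floors}, with indices modulo $98$. Glue $T_z$ to $T_{z+1}$ by the identity of $S^+$ for odd $z$, and by the identity of $S^-$ for even $z$. Since we glue along induced subcomplexes, the result is a simplicial complex $K$. All floors share $\beta$, and with it the vertices $v_i,w_i$. Write $a_z,b_z$ for the copies of $a,b$ in $T_z$.

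\begin{lemma}\label{lem:constructible}
$K$ is a constructible $3$-sphere.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:facts}. Each floor is constructible, as a union of two cones over $2$-spheres that meet in a $2$-disc. The floor $T_z$ meets $T_1\cup\dots\cup T_{z-1}$ in a $2$-disc for $1<z<98$, and in a $2$-sphere for $z=98$. So $K$ is constructible. Every triangle lies in exactly two facets, so $K$ is a sphere.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $z,z',z''$ be distinct, and let $i,j,k$ be distinct. Then the $4$-cycles $C=a_{z'}v_ia_zv_j$ and $D=b_zw_jb_{z''}w_k$ of $K$ satisfy $\lk(C,D)=1$.
\end{lemma}
\begin{proof}
Let $C_0,D_0$ be the closed curves obtained by using the straight segments in each copy of $P$ in place of their images under $\theta$. The coordinate $\eta$ is well defined on $K$, since the gluing maps are identities. The curve $C_0$ bounds two flat triangles with the common side $[v_i,v_j]\subset\beta$. These lie in $\{\eta=-1\}$, while $D_0$ lies in $\{\eta=1\}$. So $\lk(C_0,D_0)=0$.

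The pairs $(C,D)$ and $(C_0,D_0)$ differ only in the interiors of the boxes. In a box where only one strand is used, they differ by a homotopy of that strand that avoids the other curve. Both strands are used in exactly one box, namely $W_j$ in the floor $T_z$. There the full twist is undone by passing one strand through the other once, which changes the linking number by $1$.
\end{proof}

\begin{proposition}\label{prop:unshellable}
$K$ is not shellable.
\end{proposition}
\begin{proof}
Suppose that $F_1,F_2,\dots$ is a shelling. We consider only the edges $a_zv_i$ and $b_zw_i$, and call $i$ the \emph{index} of such an edge. An edge is \emph{red at time $t$} if it lies in one of $F_1,\dots,F_t$, and \emph{blue} otherwise. By Lemma~\ref{lem:ball}, at no time is a red cycle linked with a disjoint blue cycle.

Let $t_z$ be the first time at which one of $a_z,b_z$ has two red edges. No facet contains both vertices, so at time $t_z$ the other vertex has at least three blue edges. Hence there are distinct $i,j,k$ such that the edges of indices $i,j$ at the first vertex are red, and the edges of indices $j,k$ at the other vertex are blue. Choose such a triple. The \emph{type} of the floor $T_z$ consists of $(i,j,k)$ and the letter, $a$ or $b$, of the first vertex.

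There are $48$ types and $98$ floors, so three floors $z',z,z''$ have the same type. Label them so that $t_{z'}\le t_z\le t_{z''}$, and consider the time $t_z$. If the letter is $a$, then $a_{z'}v_ia_zv_j$ is red and $b_zw_jb_{z''}w_k$ is blue. If it is $b$, then $b_{z'}w_ib_zw_j$ is red and $a_zv_ja_{z''}v_k$ is blue. In both cases the two cycles are linked, by Lemma~\ref{lem:twist}, a contradiction.
\end{proof}

This proves Theorem~\ref{thm:spheres} for $k=3$. For $k>3$ take iterated suspensions of $K$. The suspension of a constructible complex is the union of two cones meeting in that complex, so it is constructible. Each iterated suspension has $K$ as a link, so it is not shellable. $\ \blacksquare$

\section{Concluding remarks: An extension and further problems}\label{sec:concluding}

Our examples are large. The graph $G$ alone has $10s^2=51840$ vertices, and we have not estimated how many rays Lemma~\ref{lem:completion} adds.

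\begin{problem}
What is the smallest number of rays of an unshellable complete simplicial fan in $\R^4$?
\end{problem}

By the toric Chow lemma, every complete rational fan has a polytopal refinement~\cite{CLS}. No bounded number of new rays suffices even for constructibility.

\begin{proposition}
For every $n$ there is a smooth complete fan in $\R^4$ that has no constructible simplicial refinement with at most $n$ new rays.
\end{proposition}
\begin{proof}
Take a smooth complete fan with more than $n$ maximal cones, and insert $\Omega_4$ into each of them. A refinement with at most $n$ new rays adds none in the interior of one of these cones. It therefore contains the corresponding copy of $\Gamma$, and Proposition~\ref{prop:main} applies.
\end{proof}

The edges in Section~\ref{sec:spheres} are curved, so that construction does not produce a fan.

\begin{problem}
Is there a complete simplicial fan that is constructible but not shellable?
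\end{problem}

Lastly, the proof of Theorem~\ref{thm:connector}$(b)$ needs the cells to be torus-invariant.

\begin{problem}
Does every smooth complete toric variety have an affine paving, if the cells are not required to be invariant?
\end{problem}

\end{document}
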